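\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\pr}{\partial}
\newcommand{\vt}{\vartheta}

\begin{document}

\begin{abstract}
We classify the multiplicity $2$ singularities of the curve shortening flow of closed immersed plane curves and find their exact blow-up rates. As consequences, we prove Grayson's conjecture that a figure-eight with lobes of equal area shrinks to a point, and the squeezed bow-tie conjecture.
\end{abstract}

\title{Curve shortening flow with multiplicity $2$ singularities in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

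Higher multiplicity is the main feature that separates immersed curves from embedded ones under the curve shortening flow. A closed embedded plane curve shrinks to a round point \cite{GH,Gr87}. An immersed curve can instead tighten a small loop, and after parabolic rescaling the two sides of the loop converge to the same line. The line retains no trace of the loop, so the shape and the speed of the singularity must be recovered from the gap between the two sheets.

In this paper, we describe all such singularities. A family of closed immersed curves $\gamma_t\subset\R^2$ is a {\bf curve shortening flow} if its normal velocity is its curvature $\kappa$. We normalize the singular time to be $0$. The Gaussian density is $1$ at a smooth embedded point and $\sqrt{2\pi/e}$ at a round point, and the next possible value is $2$. We write $f\sim g$ if $f/g\to1$.

\begin{thm}\label{thm:main}
Suppose $(\gamma_t)_{t<0}$ is a curve shortening flow of closed immersed curves with a singularity of density $2$ at the spacetime origin. Then the tangent flow is unique, and it is a line with multiplicity $2$. After an orthogonal change of coordinates this line is the $x$-axis, and the following hold as $t\to0$.
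\begin{enumerate}
\item For some $r_0>0$, $\gamma_t\cap[-r_0,r_0]^2$ consists of two graphs $u_1,u_2$ over an interval $[-L_-(t),L(t)]$. They are joined in a fold at $x=L(t)$, and $L(t)\to0$. Either $L_-\equiv r_0$, or there is a second fold and $L_-\sim L$.
\item The graphs cross exactly $m\ge1$ times. With $h\sim(m+1)\pi|t|/L$, we have $(u_2-u_1)(Lx,t)/h\to x^m$ locally uniformly for $|x|<1$.
\item If $m=1$, then $L\sim2\sqrt{|t|\ln|\ln|t||}$. If $m\geq2$, then $L\sim c|t|^{1/(m+1)}$ for some $c>0$.
\item The folds, rescaled by $h^{-1}$, converge to grim reapers of width $1$. The maximal curvature in $[-r_0,r_0]^2$ satisfies
\[
\max|\kappa|\sim\frac\pi h\sim
\begin{cases}\sqrt{\ln|\ln|t||/|t|},&m=1,\\[2pt]
\frac{c}{m+1}|t|^{-m/(m+1)},&m\ge2.\end{cases}
\]
\end{enumerate}
Every $m\geq1$ occurs, both with one fold and with two folds.
\end{thm}

No symmetry or convexity is assumed. Angenent \cite{An91b} and Altschuler \cite{Alt} showed that Type II singularities are modeled on the grim reaper, and Oaks \cite{Oa} showed that a loop contracts at a singularity. The iterated logarithm was found by Angenent and Vel\'azquez \cite{AV} for symmetric locally convex curves.

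A {\bf figure-eight} is a closed immersed curve with rotation index $0$ and exactly one double point, which is transversal. Grayson \cite{Gr89} proved that its isoperimetric ratio blows up exactly when the two lobes have equal area, and he proposed the following.

\begin{conjecture}[Grayson]\label{conj:G}
A figure-eight whose lobes have equal area shrinks to a point.
\end{conjecture}

Drugan, He and Warren \cite{DHW} proved this under a symmetry assumption. Coiculescu and Schwartz \cite{CoS} considered figure-eights with two reflection symmetries, convex lobes and a further condition on the curvature. They showed that these converge, after an anisotropic rescaling, to the bow-tie $\mathcal B_1$, where
\[
\mathcal B_m=\{(x,\pm x^m):|x|\le1\}\cup(\{\pm1\}\times[-1,1]).
\]

For $n\ge2$, an {\bf $n$-loop} is a closed immersed curve that is symmetric about the $x$-axis and has exactly two vertical tangents and $n-1$ transversal double points. It is {\bf vanishing} if it remains an $n$-loop and shrinks to a point. Angenent et al.\ \cite{A+} exhibited solutions in which several double points disappear at once. On the basis of formal asymptotics and numerics, they made the following conjecture.

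\begin{conjecture}[Squeezed bow-tie]\label{conj:B}
A vanishing $n$-loop, rescaled so that its bounding box is $[-1,1]^2$, converges to $\mathcal B_{n-1}$.
\end{conjecture}

To our knowledge both conjectures were open in general.

\begin{thm}\label{thm:conj}
Conjectures \ref{conj:G} and \ref{conj:B} are true, with convergence in the Hausdorff distance. Moreover, every singularity of a figure-eight is as in Theorem \ref{thm:main} with $m=1$. If the lobes have equal area, take the double point as origin and the line bisecting the lobes there as $x$-axis. Then the image of $\gamma_t$ under $(x,y)\mapsto(x/L,2y/h)$ converges to $\mathcal B_1$.
\end{thm}

It is instructive to compare with embedded surfaces in $\R^3$. There higher multiplicity is impossible in finite time, by Bamler and Kleiner \cite{BK}, but it occurs at infinite time, by Chen and Sun \cite{CS}. As explained in \cite{CS}, the gap between two sheets almost solves a linear equation, and a positive gap grows under the rescaled flow. Immersed sheets avoid this by crossing. The gap then follows a higher eigenfunction, and $m$ is the number of its zeros.

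\subsection{Shape of the singularities}
There are three scales, $h\ll\sqrt{|t|}\ll L$. At scale $\sqrt{|t|}$ the gap is a Hermite polynomial, and all the crossings lie here. At scale $L$ it is a multiple of $x^m$, cut off by the folds. At scale $h$ each fold is a grim reaper. The loop next to a fold has area asymptotic to $\pi|t|$, which relates $L$ and $h$.

When $m=1$ the eigenfunction is neutral, and the crossing angle decays only because of the distant folds. This is the setting of Petrovskii's criterion \cite{Pe}, and $L(t)$ is asymptotic to the boundary in the law of the iterated logarithm.

\subsection{Idea of the proof}
We adapt the method of Chen and Sun \cite{CS}, which builds on \cite{AAG}. They obtain a critical flow by interpolation, and they control its two sheets by counting intersections with a family of static solutions, the catenoids. Our static solutions are the straight lines. A line transversal to the two sheets meets the curve at most twice at all later times. This gives the uniqueness of the tangent flow, the gradient estimate and the convexity of the folds.

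Two further ingredients are needed, because the folds destroy the sheets before the singular time. The first says that a gap with boundedly many zeros cannot vanish to infinite order, and it needs no boundary condition. The second traps the whole curve near one graphical flow. Together they let us run a three circles argument in the manner of Simon \cite{Si}.

We do this for every multiplicity in Section \ref{S:lines}, since the multiplicity of a figure-eight is not known in advance. Section \ref{S:two} treats multiplicity $2$. Section \ref{S:app} proves the conjectures and constructs the examples by interpolation. We do not classify singularities of density greater than $2$.

\section{Preliminary}

\subsection{Graphs and loops}
A graphical flow $y=u(x,t)$ and its angle $\vt=\arctan u_x$ satisfy
\begin{equation}\label{graph}
u_t=\frac{u_{xx}}{1+u_x^2},\qquad \vt_t=\cos^2\vt\;\vt_{xx}.
\end{equation}
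The {\bf gap} $w=u_2-u_1$ of two graphical flows satisfies
\begin{equation}\label{gap}
w_t=(\vt_2-\vt_1)_x=(Aw_x)_x,\qquad A=\int_0^1\frac{d\sigma}{1+(\pr_xu_1+\sigma w_x)^2}.
\end{equation}
A slope bound on a backward parabolic cylinder gives scale invariant bounds for all derivatives on a smaller one \cite{EH}, and hence Schauder estimates for \eqref{gap}. We call these the {\bf interior estimates}.

A disk bounded by the flow with one corner, of interior angle $\alpha$, is a {\bf monogon}. By Gauss--Bonnet, it loses area at rate $\pi+\alpha$. A {\bf bigon}, with corners $\alpha_1,\alpha_2$, loses area at rate $\alpha_1+\alpha_2$.

We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ if $f\lesssim g\lesssim f$.

\subsection{Sturmian theorem}
We use the following theorem of Angenent \cite{An88}. Consider a nontrivial solution of a linear parabolic equation with smooth coefficients, either on a circle or on an interval at whose ends it does not vanish. Its number of zeros, counted with multiplicity, is finite after the initial time. This number is at most the number of sign changes at any earlier time, and it drops whenever there is a multiple zero.

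An affine function restricted to $\gamma_t$ solves the heat equation of $\gamma_t$, so the theorem applies to intersections with a line. Likewise, the number of vertical tangents does not increase. If $\gamma_t$ is not a multiple cover, its number of self-intersections is finite and nonincreasing, and it drops at each self-tangency \cite{An91a}.

\subsection{Tangent flows}
By Abresch and Langer \cite{AL}, a complete self-shrinking curve of locally finite length is either a line through the origin or a closed locally convex curve. In the closed case it is either the simple circle, or it is multiply covered or has a double point, and has rotation index at least $2$. In the latter cases its density exceeds $2$, by the monotonicity formula.

\begin{lem}\label{lem:tangent}
Suppose the flow reaches the spacetime origin and $r_j\to0$. Along a subsequence, $r_j^{-1}\gamma_{r_j^2t}$ converges either in $C^1$ for almost every $t$ to a closed self-shrinker, or smoothly on compact subsets of $\R^2\times(-\infty,0)$ to a finite union of lines with multiplicities. If the limit is one simple line or two transversal simple lines, then the origin is not singular.
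\end{lem}

\begin{proof}
Huisken's monotonicity formula \cite{Hu} gives, along a subsequence, local $L^2$ curvature bounds and $C^1_{loc}$ convergence to a self-shrinker for almost every $t$. It also gives local Hausdorff convergence of the supports for all $t<0$.

Suppose the limit is a union of lines. Consider a line making an angle at least $\eta>0$ with each of them. At two times of $C^1$ convergence it meets the rescaled curve in the same number of points of a large ball, and in between no intersection crosses the boundary of the ball. By the Sturmian theorem, it is not tangent to the curve in between. Thus each arc is a graph of small slope over one of the limit lines, and the interior estimates give smooth convergence.

One simple line gives a regular point by \cite{Wh}. For two transversal simple lines, \cite{Wh} shows that the rescaled curves keep a small slope in a large fixed annulus for $-1\le t<0$. The maximum principle for $\vt$ then keeps the two arcs inside the annulus graphical.
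\end{proof}

\section{Lines with multiplicity}\label{S:lines}

In this section, we assume that every tangent flow at the origin is a single line with multiplicity $M\ge2$, and that $\gamma_t$ is not a multiple cover. The goal is Proposition \ref{prop:mode}, which shows that the gaps between the sheets follow a single Hermite polynomial.

For small $r$, choose a line $e_r$ such that, with $e_r$ as $x$-axis, $r^{-1}\gamma_{r^2t}$ converges to $M$ copies of the axis as $r\to0$. In these coordinates let $Q_r=[-r,r]^2$. For fixed $\rho$, the angle between $e_r$ and $e_{\rho r}$ tends to $0$. We call the $M$ almost straight arcs near the origin {\bf strands}. They can be followed continuously in time, and at scale $r$ they are graphs $u_1,\dots,u_M$. Using large shrinking circles on both sides of $e_r$ as barriers, we see that for each fixed $R$,
\begin{equation}\label{strip}
\gamma_t\cap Q_{Rr}\text{ lies within distance }o(r)\text{ of }e_r\quad\text{for }-R^2r^2\le t<0.
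\end{equation}

\subsection{Finite order of vanishing}
For $p$ on the first strand, let $d(p,t)$ be its distance to the second strand.

\begin{lem}\label{lem:flat}
There exists $N$ such that $\sup_{|p|^2<|t|}d(p,t)$ is not $O(|t|^N)$.
\end{lem}

\begin{proof}
Suppose not. Let $q=|t|-|p|^2$ and $\Phi=N\ln q-(N^2+N)\ln|t|$. Fix $t_1$ close to $0$. On the set $\{q>0,\ t\geq t_1\}$ the function $de^\Phi$ attains a positive maximum at some $(p_N,t_N)$. The strands do not coincide at any time, so comparison with a fixed point at a late time shows that $t_N\to0$ as $N\to\infty$.

Rescale so that $t_N=-1$, and write the two strands as graphs with gap $w$. Then $d=(1+o(1))|w|$ and $A\to1$ smoothly. Regard $\Phi$ as a function of $(x,t)$ along the first strand. At the maximum point,
\[
\Phi_t=N^2+N+Nq_t/q,\qquad\Phi_x=Nq_x/q,
\]
where $q_t,q_x$ are bounded and $|q_x|\ge1/2$ if $q\le1/2$. Hence $\lambda^2:=\Phi_t+\Phi_x^2\approx N^2/q^2$, and both $|\Phi_t|$ and $\Phi_x^2$ are $O(\lambda^2)$. On parabolic neighborhoods of size $O(1/\lambda)$ we have $\Phi_{xx},\Phi_{xt}=O(N/q^2)$ and $\Phi_{tt}=O(N^2/q^2)$. So $\Phi$ is affine there up to an error $o(1)$.

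It follows that $w(x_N+y/\lambda,-1+s/\lambda^2)/w(x_N,-1)$ subconverges to a solution $w_\infty$ of the heat equation on $\R^2$ with
\[
w_\infty(0,0)=1,\qquad|w_\infty(y,s)|\le e^{-\nu y-\mu s},\qquad\nu^2+\mu=1.
\]
The function $v=e^{\nu y+\mu s}w_\infty$ is bounded and solves $v_s=v_{yy}-2\nu v_y+v$. Its Fourier transform is therefore supported at two points, so $v=c\cos(y-2\nu s+y_0)$ with $c\ne0$. Thus the number of crossings of the two strands is unbounded as $N\to\infty$. This contradicts the bound on self-intersections.
\end{proof}

\subsection{Trapping the curve}
Let $D(r)$ be the infimum of those $d$ for which there is a solution $\bar u$ of \eqref{graph} on $[-r,r]\times[-r^2,0]$ with $|\bar u_x|\le1$ and
\[
\gamma_t\cap Q_r\subset\{|y-\bar u(x,t)|\le d\}\quad\text{for }-r^2\le t<0.
\]
We call $\bar u$ a {\bf reference flow} at scale $r$ if it has this property with $d=\frac32D(r)$. We have $0<D(r)=o(r)$ by \eqref{strip}. A rescaled reference flow tends to $0$ at negative times. By the interior estimates, it does so smoothly up to time $0$, away from the parabolic boundary. In particular, for small $r$,
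\begin{equation}\label{mono}
D(\rho r)\le2D(r)\quad\text{when $\rho$ lies in a fixed compact subset of $(0,1)$.}
\end{equation}

\begin{lem}\label{lem:trap}
Fix $\delta\in(0,1)$. For small $r$ there is a solution $\hat u$ of \eqref{graph} on $[-2r,2r]\times[-\delta r^2,0]$, with slope $o(1)$ and initial value $u_1(\cdot,-\delta r^2)$, that has the following property. Suppose $|x_0|\le r$, $0<\sigma\le r$, and $s_-\le u_i-u_1\le s_+$ for all $i$ on $|x-x_0|\le\sigma$ at time $-\delta r^2$. Then every $(x_0,y)\in\gamma_t\cap Q_r$ with $-\delta r^2\le t<0$ satisfies
\[
s_--12\delta(r/\sigma)^2D(4r)\le y-\hat u(x_0,t)\le s_++12\delta(r/\sigma)^2D(4r).
\]
Moreover, $\hat u$ lies within $2D(4r)$ of a reference flow at scale $4r$.
\end{lem}

\begin{proof}
Write a reference flow at scale $4r$ as a graph $\bar u$ over $e_r$. The curve lies within vertical distance $d=2D(4r)$ of it. Let $\chi$ be a cutoff at scale $r$, equal to $1$ on $[-2r,2r]$ and supported in $(-3r,3r)$. Solve \eqref{graph} on $[-3r,3r]$ with the boundary values of $\bar u$ and initial value $\chi u_1+(1-\chi)\bar u$. After rescaling, these data are compatible and tend to $0$ smoothly. So the solution $\hat u$ exists up to time $0$, and $|\hat u_x|+r|\hat u_{xx}|=o(1)$.

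The maximum principle gives $|\hat u-\bar u|\le d$, so the curve lies within $2d$ of $\hat u$. Let
\[
\varphi=2d\sigma^{-2}\big((x-x_0)^2+3(t+\delta r^2)\big).
\]
On $|x-x_0|\le\sigma$ we have $\varphi_t>\varphi_{xx}+C|\hat u_{xx}\varphi_x|$. Hence $\hat u+s_++\varphi$ is a supersolution of \eqref{graph}, and $\hat u+s_--\varphi$ is a subsolution. Since $s_-\le0\le s_+$, they enclose the curve on the parabolic boundary. The claim follows from the avoidance principle.
\end{proof}

Joining $u_1$ to $\hat u$ at time $-\delta r^2$ gives a competitor for $D(r)$. Thus
\begin{equation}\label{improve}
D(r)\le\sup\{|u_i-u_1|:\ 1\le i\le M,\ |x|\le2r,\ -r^2\le t\le-\delta r^2\}+12\delta D(4r).
\end{equation}

\subsection{The leading mode}
We give $x$ degree $1$ and $t$ degree $2$. Let $H_k=x^k+k(k-1)x^{k-2}t+\cdots$ be the homogeneous caloric polynomial of degree $k$. For $t<0$ it is a rescaled Hermite polynomial, with $k$ simple zeros.

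\begin{lem}\label{lem:compact}
Suppose $r_j\to0$ and $\limsup_jD(\rho r_j)/D(r_j)\le C_0\rho^\beta$ for every $\rho\geq1$. Along a subsequence,
\begin{equation}\label{limit}
\frac{(u_i-u_1)(r_jx,r_j^2t)}{D(r_j)}\to\sum_{k\le\beta}c_{ik}H_k
\end{equation}
smoothly on compact subsets of $\R\times(-\infty,0)$. Let $p_k=\max_i|c_{ik}|$. For each $\rho>0$, the limit points of $D(\rho r_j)/D(r_j)$ are comparable to $\sum_kp_k\rho^k$, with constants depending only on $\beta$.
\end{lem}

\begin{proof}
The functions in \eqref{limit} solve \eqref{gap} with $A\to1$. Their limits are ancient caloric functions of growth $O((1+|x|+|t|^{1/2})^\beta)$, so they are polynomials. The lower bound for $D(\rho r_j)$ holds because gaps at scale $r$ are at most $2D(r)$. For the upper bound, apply \eqref{improve} with $r=\rho r_j$, let $j\to\infty$, and then let $\delta\to0$.
\end{proof}

\begin{prop}\label{prop:mode}
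There is an integer $k\geq1$ with the following property. Every sequence $r_j\to0$ has a subsequence along which the functions in \eqref{limit} converge to $c_iH_k$, where $c_1=0$ and $\max|c_i|\approx1$.
\end{prop}

\begin{proof}
Let $D_j=D(2^{-j})$. By Lemma \ref{lem:flat}, there is a half-integer $\beta$ such that $R_j=2^{j\beta}D_j$ is unbounded. Call $j$ a record if $R_j\geq R_i$ for all $i\le j$.

Lemma \ref{lem:compact} applies along records, and the limits have degree at most $\beta-\frac12$. Hence $R_{j+l}\ge c2^{l/2}R_j$ for each fixed $l$ and all large records $j$, with $c$ independent of $l$. So the gaps between consecutive records are bounded. By \eqref{mono}, $R_j\gtrsim\max_{i\le j}R_i$ for all large $j$. Therefore Lemma \ref{lem:compact} applies to every sequence $r_j\to0$.

Now let $\beta'<\beta$ be a half-integer and $R'_j=2^{j\beta'}D_j$. Let $\Theta=2^l$ be large. If $\sum p_k\Theta^k\lesssim\Theta^{\beta'}\sum p_k$, then $\sum_{k>\beta'}p_k\lesssim\Theta^{-1/2}\sum p_k$, and consequently
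\[
\sum p_k\Theta^{-k}\gtrsim\Theta^{1/2-\beta'}\sum p_k.
\]
By Lemma \ref{lem:compact}, for a fixed large $l$ and all large $j$, the inequality $R'_j\ge R'_{j-l}$ thus implies $R'_{j+l}\ge R'_j$. So $R'_j$ is eventually monotone along the multiples of $l$.

If it increases, then every limit satisfies $\sum p_k\rho^k\lesssim\rho^{\beta'}$ for $\rho\ge1$, and contains only degrees below $\beta'$. If it decreases, the same bound holds for $\rho\le1$, and every limit contains only degrees above $\beta'$. Since $\beta'$ is arbitrary, all limits are homogeneous of the same degree $k$. Then $D(r)=r^{k+o(1)}$, and $D(r)=o(r)$ forces $k\geq1$.
\end{proof}

\begin{coro}\label{coro:cross}
For $t$ close to $0$, the strands can be divided into two nonempty classes so that any two strands from different classes cross at distance $O(\sqrt{|t|})$ from the origin.
\end{coro}

\begin{proof}
Along any subsequence as in Proposition \ref{prop:mode}, divide the strands according to whether $c_i=0$, and use a simple zero of $H_k$.
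\end{proof}

\section{Singularities of multiplicity 2}\label{S:two}

In this section, we prove statements (1)--(4) of Theorem \ref{thm:main}. Suppose the origin is a singularity of density $2$. By Lemma \ref{lem:tangent}, every tangent flow is a line with multiplicity $2$. Also, $\gamma_t$ is not a multiple cover, since the underlying flow would then have density $1$. So Section \ref{S:lines} applies with $M=2$.

\subsection{Lines as barriers}

\begin{lem}\label{lem:lines}
Given $\eta>0$, the following holds for all small $r$ and $-r^2\le t<0$. A line making an angle at least $\eta$ with $e_r$ meets $\gamma_t\cap Q_r$ at most twice, counted with multiplicity.
\end{lem}

\begin{proof}
Suppose the line meets $\gamma_t\cap Q_r$. By \eqref{strip}, it never meets the curve on $\pr Q_{2r}$ after time $-r^2$. At time $-r^2$ it crosses each of the two strands once, transversally. Now apply the Sturmian theorem.
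\end{proof}

\begin{lem}\label{lem:unique}
The lines $e_r$ converge as $r\to0$.
\end{lem}

\begin{proof}
Let $r$ be as in Lemma \ref{lem:lines} and let $r'<r$. At time $-r'^2$ the strands cross at a point $p$ with $|p|\lesssim r'$, by Corollary \ref{coro:cross}. Choose a point $q$ on a strand with $|q-p|=r'$. The line through $p$ and $q$ meets the curve at least three times, so its angle with $e_r$ is less than $\eta$. Its angle with $e_{r'}$ is $o(1)$, and $\eta$ is arbitrary.
\end{proof}

Thus the tangent flow is unique. From now on, $e_r$ is the $x$-axis for every $r$.

\begin{lem}\label{lem:graphs}
For small $r_0$ and $-r_0^2\le t<0$, the set $\gamma_t\cap Q_{r_0}$ consists of two graphs $u_1,u_2$ over an interval $I(t)=[-L_-(t),L_+(t)]$. At an endpoint inside $(-r_0,r_0)$ they are joined in a fold. The functions $L_\pm$ are nonincreasing, and $L_\pm/\sqrt{|t|}\to\infty$.
\end{lem}

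\begin{proof}
By Lemma \ref{lem:lines}, the line $x=0$ meets the curve only in the two strands, transversally, and every critical point of $x$ on $\gamma_t\cap Q_{r_0}$ is nondegenerate. Such points move along smooth paths, local maxima to the left and local minima to the right.

Trace a local minimum in $\{x>0\}$ backward in time. It moves left and cannot reach $x=0$, so it stays in $Q_{r_0}$ until time $-r_0^2$. At that time there are no vertical tangents, so no such minimum exists. Similarly there is no local maximum in $\{x<0\}$. Hence every arc is connected to the line $x=0$ by a graph. The last claim follows from Lemma \ref{lem:tangent}.
\end{proof}

\begin{lem}\label{lem:slope}
Given $\eta\in(0,1]$, the following holds for small $r$ and $-r^2\le t<0$. If $|x|\le r$ and $|\pr_xu_i(x,t)|\geq\eta$, then $x$ is within distance $CD(4r)/\eta=o(r)$ of a fold.
\end{lem}

\begin{proof}
Both graphs lie within $2D(4r)$ of a reference flow of slope $o(1)$. The tangent line to $u_i$ at $x$ crosses this band within horizontal distance $CD(4r)/\eta$. If the other graph were defined over that range, the line would meet it too. This would be a third intersection, contrary to Lemma \ref{lem:lines}.
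\end{proof}

If neither $L_+$ nor $L_-$ tended to $0$, the slopes would be bounded near the origin, and the origin would not be singular. After a reflection, we may assume that $L:=L_+\to0$. After decreasing $r_0$, either $L_-\equiv r_0$ or $L_-\to0$.

\subsection{The gap up to the folds}
Let $w=u_2-u_1$, let $k$ be as in Proposition \ref{prop:mode}, and put $a(r)=\pr_x^kw(0,-r^2)/k!$. Label the strands so that $a>0$ for small $r$. As $r\to0$,
\begin{equation}\label{amp}
a(r)r^k\approx D(r),\qquad\frac{w(rx,r^2t)}{a(r)r^k}\to H_k,\qquad\frac{a(\rho r)}{a(r)}\to1,
\end{equation}
the last locally uniformly in $\rho>0$. In particular, for each $\e>0$ we have $\rho^{-\e}\lesssim a(\rho r)/a(r)\lesssim\rho^\e$ whenever $\rho\ge1$ and $\rho r$ is small.

\begin{lem}\label{lem:gap}
Suppose $r_j\to0$ and $t_j/r_j^2\to0$, and let $w_j(x)=w(r_jx,t_j)/(a(r_j)r_j^k)$.
\begin{enumerate}
\item $w_j\to x^k$ uniformly on bounded sets that stay a positive distance inside $I(t_j)/r_j$.
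\item $|w_j|\le|x|^k+o(1)$ uniformly on bounded subsets of $I(t_j)/r_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $I(t)$ shrinks, Lemma \ref{lem:slope} bounds the slopes near the sets in (1) up to time $t_j$. The normalized gap is bounded, so the interior estimates extend the convergence in \eqref{amp} up to that time.

For (2), apply Lemma \ref{lem:trap} with $r$ a large multiple of $r_j$. It bounds $|w|$ by $s_+-s_-+24\delta(r/\sigma)^2D(4r)$, and \eqref{amp} gives the limits of $s_\pm$. Let $j\to\infty$, then $\delta\to0$, and then $\sigma/r\to0$.
\end{proof}

\begin{prop}\label{prop:area}
After decreasing $r_0$, the graphs cross exactly $m=k$ times for $t$ close to $0$. Moreover,
\begin{equation}\label{area}
a(L)L^{m+1}\sim(m+1)\pi|t|,
\end{equation}
and $L_-\sim L$ if there is a second fold.
\end{prop}

\begin{proof}
The number of double points is eventually constant, so they are transversal and move continuously. By \eqref{amp}, there are $k$ crossings with $|x|\lesssim\sqrt{|t|}$. By Lemma \ref{lem:gap}(1) with $r=|x|$, we can decrease $r_0$ so that any other crossing is at distance $o(L_\pm)$ from a fold.

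Suppose there are such crossings, say on the right. Consider the bigon between the last inner crossing and the first of these. By Lemma \ref{lem:gap}, its area is asymptotic to $a(L)L^{k+1}/(k+1)$. This area tends to $0$ and decreases at rate at most $2\pi$, so $a(L)L^{k+1}\lesssim|t|$. Then the monogon at the fold has area $o(|t|)$, by Lemma \ref{lem:gap}(2). But it loses area at rate at least $\pi$ and survives until time $0$, a contradiction.

So $m=k$, and the monogon at the fold has area asymptotic to $a(L)L^{m+1}/(m+1)$. Its corner angle tends to $0$, so this area is also asymptotic to $\pi|t|$. The same holds at a second fold, and \eqref{amp} then gives $L_-\sim L$.
\end{proof}

With $h=a(L)L^m\approx D(L)$, this proves (1) and (2) of Theorem \ref{thm:main}. Next we estimate the individual graphs.

\begin{lem}\label{lem:excess}
If $m\ge2$, then $|y|\lesssim r^{3/2}$ on $\gamma_t\cap Q_r$ for $-r^2\le t<0$. If $m=1$, there are affine functions $g_r$ such that
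\[
|y-g_r(x)|\lesssim\rho^{3/2}D(r)\quad\text{on }\gamma_t\cap Q_{\rho r},\quad\text{for }-\rho^2r^2\le t<0\text{ and }1\le\rho\le r_0/r.
\]
\end{lem}

\begin{proof}
Let $g_r$ minimize the supremum $E(r)$ of $|y-g_r(x)|$ over $\gamma_t\cap Q_r$, $-r^2\le t<0$. Let $\bar u$ be a reference flow at scale $r$. While the graphs cover $[-r,r]$, we have $|\bar u-g_r|\lesssim E(r)+D(r)$. By \eqref{area}, they do so until a time $t$ with $|t|\lesssim rD(r)$. After that time, $\bar u$ changes by $O(D(r))$ on $|x|\le r/2$, because $|\bar u_t|\lesssim1/r$. Thus
\begin{equation}\label{refflat}
|\bar u-g_r|\lesssim E(r)+D(r)\quad\text{on }[-r/2,r/2]\times[-r^2/4,0].
\end{equation}
The function $\bar u-g_r$ solves a uniformly parabolic linear equation. Its second order interior estimate gives, for $\rho\le1/4$,
\[
E(\rho r)\le C\rho^2E(r)+CD(r).
\]

Fix a small $\rho$ and iterate, using \eqref{amp}. We get $E(r)\lesssim r^{3/2}$ if $m\geq2$, and $E(r)\lesssim D(r)$ if $m=1$. Since $|g_{2r}-g_r|\lesssim E(2r)$ on $[-r,r]$, both claims follow by summing over dyadic scales. In the first case we also use that the graphs of $g_r$ converge to the $x$-axis.
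\end{proof}

\subsection{The length of the loop}
We use the variables $\tau=-\ln|t|$ and $\xi=x/\sqrt{|t|}$.

\begin{prop}\label{prop:power}
If $m\geq2$, then $a(r)$ converges to a positive constant as $r\to0$.
\end{prop}

\begin{proof}
Let $r=\sqrt{|t|}$. By \eqref{area}, $L=|t|^{1/(m+1)+o(1)}\gg\tau r$. Lemma \ref{lem:excess} and the interior estimates therefore give $|A-1|+r|A_x|\lesssim\tau^3r$ on $|\xi|\le\tau$. Let $\chi$ be a smooth cutoff in $\xi/\tau$, equal to $1$ for $|\xi|\le\tau/2$ and $0$ for $|\xi|\ge\tau$. Define
\[
\psi=\frac{(-1)^m}{m!}\pr_x^m\Big((4\pi|t|)^{-1/2}e^{-\xi^2/4}\Big),\qquad b(t)=\int w\chi\psi\,dx.
\]
Then $\psi_t+\psi_{xx}=0$ and $\int H_m\psi\,dx=1$. By \eqref{amp}, we have $|w|\lesssim a(r)r^m(1+|\xi|)^{m+1}$, and so $b\sim a(r)$. By \eqref{gap},
\[
|b'|=\Big|\int w\big((\chi\psi)_t+(A(\chi\psi)_x)_x\big)dx\Big|\lesssim\frac{b}{|t|}\big(\tau^3r+e^{-\tau^2/20}\big).
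\]
Hence $(\ln b)'$ is integrable up to $t=0$.
\end{proof}

\begin{prop}\label{prop:loglog}
If $m=1$, then $\ell:=L/\sqrt{|t|}$ satisfies $\ell^2\sim4\ln\tau$.
\end{prop}

\begin{proof}
Let $\theta(t)=a(\sqrt{|t|})$, so that $\theta\sim\vt_2(0,t)-\vt_1(0,t)$. By \eqref{area} and \eqref{amp},
\begin{equation}\label{ell}
\ell^2\sim2\pi/a(L),\qquad\theta=\ell^{-2+o(1)}.
\end{equation}
The gap is positive on the right and negative on the left. So at each fold $\vt_2=-\pi/2$ and $\vt_1=\pi/2$.

\smallskip\noindent\textbf{Claim 1.} On $I(t)$ we have $|\vt_i(x,t)-\vt_i(0,t)|\le o(\theta)(1+\xi^4)$.

Let $r=\sqrt{|t|}$. By Lemma \ref{lem:excess}, the rescalings of $(u_i-g_r)/D(r)$ subconverge to ancient caloric functions of subquadratic growth, which are affine in $x$ and constant in time. This proves the claim for bounded $\xi$. For $1\le|\xi|\le\ell/2$, the same lemma and the interior estimates at scale $|x|$ bound the left side by $C\theta|\xi|^{1/2}$. For $|\xi|\ge\ell/2$ the left side is at most $\pi$, while $\theta\ell^4\to\infty$. In this last range we choose the factor $o(\theta)$ so that the right side is at least $\pi$.

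\smallskip\noindent\textbf{Claim 2.} Let $\theta_1,\ell_1,\tau_1$ be the values at time $t_1$, and fix a small $\e>0$. As $t_1\to0$, uniformly in $t\in[t_1,0)$,
\begin{gather}
\theta(t)\le(1+o(1))\theta_1,\qquad\ell(t)\ge(1-o(1))\ell_1,\label{down}\\
\theta(t)\ge(1-o(1))\theta_1-C_\e(1+\tau-\tau_1)e^{-(1-4\e)\ell_1^2/4}.\label{up}
\end{gather}

A convex caloric function is a supersolution of the equation for $\vt$ in \eqref{graph}. Let $\Pi=1+t_1^{-2}H_4(x,t-t_1)$, which is convex for $t\geq t_1$. By Claim 1 and the values at the folds, the maximum principle gives
\begin{equation}\label{angles}
\vt_2\le\vt_2(0,t_1)+o(\theta_1)\Pi,\qquad\vt_1\ge\vt_1(0,t_1)-o(\theta_1)\Pi.
\end{equation}
At $x=0$ this is the first inequality in \eqref{down}. It says that $a$ is almost increasing, so the second follows from \eqref{ell} and the monotonicity of $L$.

For the opposite bound, let $s_j=(1-\e)^jt_1$. During $[s_j,s_{j+1}]$ the folds lie in $|x|\ge X_j:=(1-2\e)\ell_1\sqrt{|s_j|}$. Put $\nu_j=X_j/(2|s_j|)$ and
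\[
f_j=2\cosh(\nu_jx)\exp\big(-\nu_jX_j+\nu_j^2(t-s_j)\big).
\]
This function is positive, convex and caloric. It is at least $1$ at the folds during $[s_j,s_{j+1}]$, and $f_j(0,t)\le2e^{-(1-4\e)\ell_1^2/4}$ for $t<0$. The maximum principle gives
\[
\vt_2\ge\vt_2(0,t_1)-o(\theta_1)\Pi-\pi\sum_jf_j,
\]
where the sum runs over the $O_\e(1+\tau-\tau_1)$ intervals that meet $[t_1,t]$. The symmetric bound holds for $\vt_1$, and \eqref{up} follows.

\smallskip\noindent\textbf{Claim 3.} $\ell^2\le(4+o(1))\ln\tau$.

First apply Claim 2 with $t_1=-L(t)^2$. Here $\tau-\tau_1=2\ln\ell(t)$, and $\ell_1=\ell(t)^{1+o(1)}$ by \eqref{ell}. We obtain $\theta(t)\sim a(L(t))$, and hence $\theta\ell^2\to2\pi$. For general $t_1$, Claim 2 now shows that $\ell\sim\ell_1$ throughout the window
\[
\tau_1\le\tau\le\tau_1+e^{(1-5\e)\ell_1^2/4}.
\]
Given a large $\tau$, choose $\tau_1<\tau$ with $\ell_1=(1-\e)\ell(\tau)$. Then $\tau$ lies beyond this window, so $4\ln\tau\ge(1-5\e)(1-\e)^2\ell(\tau)^2$.

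\smallskip\noindent\textbf{Claim 4.} $\ell^2\ge(4-o(1))\ln\tau$.

Fix a small $\eta>0$. By \eqref{angles}, there is $r_\eta>0$ such that $\vt_2\le\eta$ for $|x|\le r_\eta$ and $t$ close to $0$. In this region let $Z=\vt_2+\eta$. It is negative at the folds. Where it is positive, it solves
\[
Z_\tau=\mathcal LZ:=\cos^2\vt_2\,Z_{\xi\xi}-\tfrac12\xi Z_\xi,\qquad\text{with }\cos^2\vt_2\geq\cos^2\eta.
\]
Fix a large $\tau_*$. By \eqref{down}, $\ell\le\Lambda$ on $[\tau_*/2,\tau_*]$ for some $\Lambda\sim\ell(\tau_*)$. Let $\beta=1/(4\cos^2\eta)$, and define
\[
\phi(\xi)=\int_\xi^{\Lambda+1}e^{\beta(s+2)_+^2}ds,\qquad P=\phi(-2)\le(\Lambda+3)e^{\beta(\Lambda+3)^2}.
\]
The function $\phi$ is concave, and $\phi\ge1$ for $\xi\le\Lambda$. Where $Z>0$, we have $\mathcal L\phi\le-1$ for $\xi\geq-2$, and $\mathcal L\phi=\xi/2$ for $\xi\le-2$. In both ranges $\mathcal L\phi\le-\phi/P$.

The supersolution $e^{-(\tau-\tau_*/2)/P}\phi$ exceeds $Z$ at time $\tau_*/2$ and at the folds. It also does so at $x=-r_\eta$, where $\phi\gtrsim e^{\tau/2}$. Hence $Z(0,\tau_*)\le Pe^{-\tau_*/(2P)}$. But $Z(0,\tau_*)\to\eta$, so $\tau_*\le2P\ln(2P/\eta)$. Thus $\ln\tau_*\le(\beta+o(1))\Lambda^2$, and we let $\eta\to0$.
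\end{proof}

Together with \eqref{area}, these two propositions prove (3) of Theorem \ref{thm:main}.

\subsection{The curvature at the folds}
We treat the right fold. A second fold is handled in the same way.

\begin{lem}\label{lem:width}
For each large fixed $K$, $w(L-Kh,t)/h=1+O(1/K)+o(1)$ as $t\to0$.
\end{lem}

\begin{proof}
Fix $t_0$ close to $0$, and write $L,h$ for the values at $t_0$. For $|x|\le2L$ and $-4L^2\le t\le t_0$ we have $|w|\lesssim h$. By Lemma \ref{lem:slope}, the slopes there are at most $1/2$ at distance at least $C_1h$ from the folds.

Suppose $L(t)\le3L/2$, and let $x_1=L(t)-2C_1h$. The region between the graphs to the right of $x_1$ has area $O(h^2)$. By \eqref{gap}, it loses area at rate $\pi+(\vt_2-\vt_1)(x_1)\geq\pi/2$ until the fold comes within $C_1h$ of $x_1$. So the fold advances by $C_1h$ in time $O(h^2)$. Hence
\[
L(t_0-s)\geq\min\{3L/2,\ L+cs/h-Ch\}\quad\text{for }0\le s\le L^2.
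\]

Let $x_0=L-Kh$. The slopes are therefore at most $1/2$ on the backward cylinder centered at $(x_0,t_0-s)$ of radius $R\approx\min\{Kh+s/h,L\}$. The interior estimates give $|w_t(x_0,t_0-s)|\lesssim h/R^2$. Integrating over $0\le s\le\delta L^2$, we get
\[
|w(x_0,t_0)-w(x_0,t_0-\delta L^2)|\lesssim h/K+\delta h.
\]
By \eqref{amp}, $w(x_0,t_0-\delta L^2)=(1+O(\delta)+o(1))h$. Now let $\delta\to0$.
\end{proof}

\begin{prop}\label{prop:reaper}
Statement (4) of Theorem \ref{thm:main} holds.
\end{prop}

\begin{proof}
By Lemma \ref{lem:slope} and the interior estimates, $h|\kappa|\lesssim1/K+o(1)$ at distance at least $Kh$ from the folds, for large $K$. Also $h^2\ll|t|$, so $h$ is asymptotically constant on time intervals of length $O(h^2)$.

Consider a smooth, complete, nonflat ancient blow-up limit at a scale $O(h)$. It is noncompact. By Lemma \ref{lem:lines}, it crosses each non-horizontal line at most twice, so it is convex. The convex ancient solutions are the lines, circles, Angenent ovals and grim reapers \cite{BLT}. So the limit is a grim reaper.

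Suppose $h|\kappa|$ is unbounded. The usual point selection gives such a limit at a scale $o(h)$, based within $O(h)$ of a fold. A grim reaper is enclosed by two non-horizontal tangent lines that form an arbitrarily small angle $\eta$. By Lemma \ref{lem:lines}, the corresponding tangent lines of $\gamma_t$ have no other intersection with the curve in a fixed neighborhood of the origin. So in that neighborhood the curve lies in a wedge of angle $\eta+o(1)$, whose vertex is within $o(h)$ of the base point. However, for a large fixed $K$, the vertical chord in Lemma \ref{lem:width} subtends an angle at least $c/K$ from this vertex. This is a contradiction for small $\eta$.

Thus $h|\kappa|$ is bounded, and the flows rescaled by $h^{-1}$ at a fold subconverge to a grim reaper. By Lemma \ref{lem:width}, it is horizontal and has width $1$. So its maximal curvature is $\pi$. The explicit rates follow from \eqref{area} and statement (3).
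\end{proof}

\section{Figure-eights and $n$-loops}\label{S:app}

In this section, we first prove Theorem \ref{thm:conj}. Then we construct the examples claimed in Theorem \ref{thm:main}.

\subsection{The two conjectures}
A figure-eight remains a figure-eight until the singular time, because a curve of rotation index $0$ cannot be embedded.

\begin{lem}\label{lem:density}
Suppose $\gamma_t$ is a figure-eight for all $t<0$, or an $n$-loop for all $t<0$. Then every singularity at time $0$ has density $2$. For an $n$-loop, the tangent line is the axis of symmetry.
\end{lem}

\begin{proof}
The rotation index is $0$ or $\pm1$, and the curve is not embedded. So no tangent flow is closed.

Suppose a tangent flow contains lines in different directions. The corresponding strands cross. For a figure-eight, this leaves only two simple lines. For an $n$-loop, every crossing lies on the axis and is formed by mirror images, so none of the lines is vertical. A vertical line meets an $n$-loop at most twice, so again there are only two simple lines. In both cases the point is regular, by Lemma \ref{lem:tangent}.

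Hence at a singular point every tangent flow is one line with multiplicity $M\geq2$. If $M\ge3$, Corollary \ref{coro:cross} gives a strand that crosses two others. This is impossible for a figure-eight. For an $n$-loop, $M\ge3$ forces the line to be vertical. Then each strand meets the axis at most once, so it has at most one crossing. Thus $M=2$.

Finally, by Proposition \ref{prop:area} a monogon shrinks to the singular point. For an $n$-loop, the axis of symmetry passes through the corner and the tip of this monogon, so it meets the curve three times nearby. By Lemma \ref{lem:lines}, it is the tangent line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
By Lemma \ref{lem:density}, the results of Section \ref{S:two} apply at each singularity of a figure-eight, with $m=1$. The monogon at the right fold is one lobe, and its area tends to $0$.

Suppose the lobes have equal area initially. The signed area is constant when the rotation index is $0$, so the area of the other lobe tends to $0$ as well. That lobe contains the region between the graphs to the left of the crossing. If $L_-\equiv r_0$, then Lemma \ref{lem:gap}(1) bounds the area of this region from below. So there is a second fold. The two graphs then form the whole curve, and it shrinks to the origin. This proves Conjecture \ref{conj:G}.

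To find the shape, let $r=L(t)$ and consider $(u_i-g_r)/h$ in the variable $x/r$. As in Claim 1 of Proposition \ref{prop:loglog}, these functions subconverge at negative rescaled times to affine functions, whose difference is $x$. As in Lemma \ref{lem:gap}(1), the convergence persists at time $t$ on compact subsets of $(-1,1)$.

Now apply Lemma \ref{lem:trap} at scale $2r$. By \eqref{refflat}, $(\hat u-g_r)/h$ is bounded, so it stays within $O(\delta)$ of its initial value. Letting $\delta\to0$ and then $\sigma/r\to0$, we see that the whole rescaled curve lies between the two affine functions, up to an error $o(1)$. The two graphs are joined at $x/r=\pm1+o(1)$, so the joining arcs converge to the vertical segments between these functions. Finally, the bisector has slope $o(1)$, so rotating it to the horizontal has the same effect as a shear, up to a negligible error. The limit is $\mathcal B_1$.

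For a vanishing $n$-loop the whole curve shrinks to the singular point. So there are two folds, $m=n-1$, and $u_2=-u_1=w/2$. By Lemma \ref{lem:gap} with $r=L$, the image of $\gamma_t$ under $(x,y)\mapsto(x/L,2y/h)$ converges to $\mathcal B_{n-1}$. In particular its bounding box converges to $[-1,1]^2$. This proves Conjecture \ref{conj:B}.
\end{proof}

\subsection{Interpolation family of curves}
The next proposition completes the proof of Theorem \ref{thm:main}. Examples with several vanishing double points go back to \cite{A+}. We give one argument that covers both types of singularity. In this subsection the flows start at time $0$.

\begin{prop}
For every $m\geq1$, there is a singularity of density $2$ with $m$ crossings and two folds, and there is one with $m$ crossings and one fold.
\end{prop}

\begin{proof}
For $b<0$ and $b<x_1<\dots<x_m<1$, consider the $(m+1)$-loop
\[
y=\pm\sqrt{(x-b)(1-x)}\,\prod_{i=1}^m(x-x_i).
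\]
The parameter $s=(x_1,\dots,x_m)$ ranges over the interior of a simplex $\Delta$. Let $T(s)$ be the supremum of the times up to which the flow is smooth and has $m$ double points. Before $T(s)$ the curve is an $(m+1)$-loop, by the Sturmian theorem. Let $\mathcal A_0,\dots,\mathcal A_m$ be the areas of its loops, from left to right. They satisfy $|\pr_t\mathcal A_i|\le2\pi$, and the two end loops lose area at rate at least $\pi$.

At least one area vanishes at $T(s)$. If the flow is singular then, an end loop vanishes, by Lemma \ref{lem:density} and Proposition \ref{prop:area}. Otherwise two double points merge.

The function $T$ is lower semicontinuous, by continuous dependence on the initial curve. It is also upper semicontinuous. If an end loop vanishes at $T(s)$, then nearby flows have a small end loop just before $T(s)$, and that loop disappears shortly afterwards. Otherwise the flow continues smoothly and has fewer than $m$ double points, all transversal, at a slightly later time. The same then holds for nearby flows. These two arguments also show that $T(s)\to0$ as $s\to\pr\Delta$.

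Hence $\Psi(s)=(\mathcal A_0,\dots,\mathcal A_m)|_{t=T(s)}$ extends to a continuous map from $\Delta$ to the boundary of the nonnegative orthant. On $\pr\Delta$ it is the vector of initial areas. In particular, it is nonzero there, and its $i$-th component vanishes on the face where the $i$-th loop degenerates.

If $\Psi$ had no zero, then $\Psi/\sum_i\Psi_i$ would map $\Delta$ to the boundary of the standard simplex and send each face into the corresponding face. Its restriction to $\pr\Delta$ would have degree $\pm1$, which is impossible. So for some $s$ all the areas vanish at time $T(s)$.

An end loop cannot vanish along a smooth flow, so this time is singular. By Lemma \ref{lem:density}, the singularity has density $2$. If it had only one fold, the loop on its other side would keep a positive area, by Lemma \ref{lem:gap}(1). Thus it has two folds and contains all $m$ crossings.

For one fold, fix $x_1=0$ and take $b$ very negative. Initially $\mathcal A_0\gtrsim|b|^{m+2}$, while $T(s)\le\mathcal A_m/\pi\lesssim|b|^{1/2}$. So $\mathcal A_0$ stays bounded away from $0$. Apply the same argument to $(x_2,\dots,x_m)$ and $(\mathcal A_1,\dots,\mathcal A_m)$. We obtain a flow for which exactly these $m$ areas vanish. Its singularity has one fold, and the loop on the other side is the only surviving one. Hence the singularity contains all $m$ crossings.
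\end{proof}

\end{document}
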